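\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}
\usepackage[hmargin=1in,vmargin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ve}{\varepsilon}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\scal}{\operatorname{scal}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\id}{\operatorname{id}}

\title{Ricci flow on complete orbifolds with positive isotropic curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complete Riemannian orbifold of dimension $n\geq 4$, whose curvature is bounded and whose isotropic curvature is bounded below by a positive constant, is a connected sum of spherical orbifolds. Nothing is assumed about compactness, the injectivity radius, the singular set, or incompressible space forms. Examples on $\bR^2\times\bS^{n-2}$ show that neither curvature bound can be dropped.

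The proof is a surgery construction that uses no noncollapsing estimate for the flow. It rests on a cylindrical estimate for Hamilton's ODE and on a derivative estimate for ancient solutions that comes from the contracted Bianchi identity.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We extend the classification of compact manifolds with positive isotropic curvature (PIC) to complete orbifolds, which may be collapsed and may have arbitrary singularities. The PIC condition asks that
\[
R_{1313}+R_{1414}+R_{2323}+R_{2424}-2R_{1234}>0
\]
for every orthonormal four-frame. It goes back to Micallef and Moore~\cite{MM}. Brendle and Tsiamis~\cite{BT} recently showed, in all dimensions $n\geq4$, that a compact PIC manifold without nontrivial incompressible $(n-1)$-dimensional space forms is a connected sum of standard quotients of $\bS^n$ and $\bS^{n-1}\times\bR$.

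We prove the following theorem.

\begin{theorem}\label{thm:main}
Let $(M^n,g)$, $n\geq4$, be a complete connected Riemannian orbifold. Suppose that the curvature of $g$ is bounded and that its isotropic curvature is bounded below by a positive constant.
\begin{enumerate}[(i)]
\item $M$ is diffeomorphic to a connected sum of spherical orbifolds $\bS^n/G$, with $G\subset O(n+1)$ finite.
\item If $M$ is a manifold, then there is a finite collection of manifolds, each a quotient of $\bS^n$ or $\bS^{n-1}\times\bR$ by standard isometries, such that $M$ is diffeomorphic to a connected sum of members of this collection.
\end{enumerate}
The sums are taken along a graph, and they are finite if $M$ is compact.
\end{theorem}

The converse of (ii) follows from the gluing construction of Micallef and Wang~\cite{MW}; see~\cite{Hu-open}.

The use of Ricci flow for this problem began with Hamilton~\cite{H97} in dimension four, where the compact classification was completed in~\cite{CZ,CTZ}. Brendle~\cite{B19} proved a pinching estimate for $n\geq12$ and adapted Perelman's surgery~\cite{P1,P2} to it. The pinching estimate was extended to lower dimensions by Chen~\cite{Chen} and Cho~\cite{Cho}, and to all $n\geq5$ in~\cite{BT}. Chow and Wang~\cite{CW1} treated $n\in\{5,6\}$, up to finite covers, by minimal surface methods.

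The closest results to Theorem~\ref{thm:main} are due to Huang. In~\cite{Hu-compact} he removed the hypothesis on incompressible space forms and classified compact PIC orbifolds with \emph{isolated} singularities. His argument applies in every dimension in which the pinching estimate holds, so the compact manifold case of Theorem~\ref{thm:main} follows from~\cite{Hu-compact} and~\cite{BT}. In~\cite{Hu-open} he treated noncompact manifolds, and orbifolds with isolated singularities, for $n\geq12$ and under a \emph{uniform lower bound for the volume of unit balls}. For $n=4$, he allowed general singularities under a bounded geometry assumption~\cite{Hu-four}. Theorem~\ref{thm:main} removes the volume bound in every dimension, and the restriction on the singular set for $n\geq5$. The two remaining hypotheses are both necessary.

\begin{theorem}\label{thm:sharp}
For $n\geq4$, the manifold $\bR^2\times\bS^{n-2}$ is not a connected sum of spherical orbifolds. It carries
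\begin{enumerate}[(i)]
\item a complete metric with isotropic curvature at least $\frac12$ and $|\Rm|\leq C(1+d(x_0,\cdot)^2)$;
\item a complete PIC metric with bounded curvature and positive injectivity radius.
\end{enumerate}
\end{theorem}

These metrics are built with the conformal product construction that Chow and Wang~\cite{CW2} used to disprove Gromov's width conjecture for PIC. We do not know whether the two hypotheses of Theorem~\ref{thm:main} can be replaced by a scale-invariant bound for $|\Rm|$ in terms of the least isotropic curvature.

Because the singular set is arbitrary, Theorem~\ref{thm:main} has content even in the compact case. It gives the orbifold form of the conjectures of Gromov and Schoen, and it linearizes isometric group actions. For related work in dimension three, see~\cite{DL,KL14}.

\begin{corollary}\label{cor:compact}
Let $M^n$, $n\geq4$, be a compact connected PIC orbifold.
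\begin{enumerate}[(i)]
\item The orbifold fundamental group of $M$ is virtually free, and $M$ is finitely covered by $\bS^n$ or by a connected sum of copies of $\bS^{n-1}\times\bS^1$.
\item If the orbifold fundamental group is finite, then $M$ is diffeomorphic to a spherical orbifold. In particular, every finite group of isometries of a compact simply connected PIC manifold is smoothly conjugate to a linear action on $\bS^n$.
\end{enumerate}
\end{corollary}

Along the way, we remove the noncollapsing hypothesis from the theorem of Brendle and Naff~\cite{BN}. The work of Cho and Li~\cite{CL} retains noncollapsing and removes other hypotheses. A solution is called \textbf{uniformly PIC} if its isotropic curvature is at least a fixed positive multiple of its scalar curvature.

\begin{theorem}\label{thm:ancient}
Let $(M^n,g(t))$, $n\geq4$, be a complete, noncompact, nonflat ancient solution of the Ricci flow on a manifold. Suppose that it has bounded curvature and is weakly PIC2 and uniformly PIC. Then it is the Bryant soliton or a quotient of a shrinking round cylinder.
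\end{theorem}

\subsection{Strategy of the proof}

We take the pinching estimate of~\cite{H97,B19,BT} as given and sharpen it as follows. Here $I$ is the curvature tensor of the unit sphere, $C_v$ is that of the unit cylinder with axis $v$, and $E=\frac12\scal\cdot\id-\Ric$ is the Einstein tensor. Pinching families are defined in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:technical}
Let $n\geq4$ and $0<t_1<T$. Every compact set of strictly PIC curvature tensors lies in the initial set of a pinching family $\{F_t\}_{t\in[0,T]}$ with the following properties.
\begin{enumerate}[(i)]
\item The family is asymptotic to a closed cone $K$. There are $\theta,\eta>0$ such that every $R\in K$ is weakly PIC2, $R-\theta\scal(R)I$ is weakly PIC, and $E\geq\eta\scal(R)\id$. Moreover, if $R\in K$ and $\Ric(v,v)=0$ for a unit vector $v$, then $R$ is a multiple of $C_v$.
\item There are a constant $\Lambda_0$ and an open convex $O(n)$-invariant cone $U$, containing $(1-s)C_v+sI$ for $0<s\leq1$, such that $\{R\in U:\scal(R)\geq\Lambda_0\}\subset F_t$ for $t\geq t_1$.
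\end{enumerate}
\end{theorem}

The last assertion of (i) is an analogue of the cylindrical estimate of Huisken and Sinestrari~\cite{HS}. It lets us recognize necks in a single local chart, where collapsing plays no role. A blow-up limit that is not cylindrical is positively curved, and a convex function then unwraps the collapse.

The inequality $E\geq\eta\scal\cdot\id$ is the key to Theorem~\ref{thm:ancient}. If the derivative estimate for the scalar curvature failed, the curvature would linearize to an ancient solution of the heat equation. The identity $\operatorname{div}E=0$ prevents such a solution from growing.

The outline of the surgery argument is Perelman's. We perform surgery at a fixed curvature threshold, following Bessi\`eres, Besson and Maillot~\cite{BBM}. We use Hamilton's normal necks and conformal bending~\cite{H97}, and we study collapsed sequences in exponential charts, as in~\cite{Lott}. Our caps are pieces of the Bryant soliton (compare the cap extensions of Bamler and Kleiner~\cite{BK}), so no standard solution is needed.

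Section~\ref{sec:prelim} collects the results that we quote, and Section~\ref{sec:pinching} proves Theorem~\ref{thm:technical}. Sections~\ref{sec:limits} and~\ref{sec:ancient} treat collapsed limits and ancient solutions. We describe the surgery in Section~\ref{sec:surgery} and establish canonical neighborhoods in Section~\ref{sec:cn}. The main results are deduced in Section~\ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

We use the notation of~\cite{BT}. Thus $I=\frac12\id\owedge\id$ and $C_v=I-(v\otimes v)\owedge\id$. Hamilton's ODE is $\frac{d}{dt}R=\cQ(R)$, where
\[
\cQ(R)_{ijkl}=\sum_{p,q}\bigl(R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}\bigr).
\]
We have $\Ric(\cQ(R))_{ik}=2\sum_{p,q}R_{ipkq}\Ric_{pq}$ and $\scal(\cQ(R))=2|\Ric|^2$. A tensor is weakly PIC1, respectively PIC2, if its product with $\bR$, respectively $\bR^2$, is weakly PIC. The word \emph{strictly} refers to the interior of the corresponding cone. A weakly PIC2 tensor has nonnegative sectional curvature, so that $|R|\leq C\scal$ and $0\leq\Ric\leq\frac12\scal\cdot\id$. We put
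\[
K_\theta:=\{R\text{ weakly PIC2}:R-\theta\scal(R)I\text{ is weakly PIC}\},\qquad \rho:=\Bigl(\frac{(n-1)(n-2)}{\scal}\Bigr)^{1/2}.
\]
On a round cylinder, $\rho$ is the radius.

Orbifolds are smooth and effective, and mirror singularities are allowed. A map from a manifold to an orbifold is \textbf{\'etale} if it lifts to a local diffeomorphism in orbifold charts. If the curvature is bounded near $x$, then $\exp_x$ is \'etale on a ball of definite radius. We call this ball, with the pulled-back metric, the \textbf{chart at $x$}. Comparison geometry, Shi's existence theorem and derivative estimates~\cite{Shi}, and the maximum principle for complete solutions of bounded curvature~\cite{Chow} need no injectivity radius bound, and their proofs apply to orbifolds; see~\cite{KL14,Hu-four}. We pass to subsequences without comment.

A \textbf{pinching family} is a family of closed convex $O(n)$-invariant sets $F_t$ that is invariant under Hamilton's ODE and such that $\{(t,R):R\in F_t\}$ is closed. It is \textbf{asymptotic} to a cone $K$ if $K$ contains every limit of $R_j/|R_j|$ with $R_j\in F_{t_j}$ and $|R_j|\to\infty$.

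\begin{theorem}\label{thm:quoted}
The following statements are known.
\begin{enumerate}[(a)]
\item Let $n\geq4$ and $T>0$. Every compact set of strictly PIC tensors lies in the initial set of a pinching family on $[0,T]$ that is asymptotic to $K_\theta$ for some $\theta>0$.
\item In dimension $m\geq3$, every compact set of strictly PIC1 tensors lies in a time-independent pinching set that is asymptotic to the ray through $I$. For $m=3$, strictly PIC1 means $\Ric>0$.
\item A compact strictly PIC2 orbifold is diffeomorphic to a spherical orbifold.
\item A complete weakly PIC2 solution on $(-T,0]$, with bounded curvature on compact time intervals, satisfies $\partial_t\scal+\frac{\scal}{t+T}+2\langle\nabla\scal,V\rangle+2\Ric(V,V)\geq0$ for all $V$.
\item Theorem~\ref{thm:ancient} holds for solutions that are $\kappa$-noncollapsed on all scales.
\end{enumerate}
\end{theorem}

For $n=4$, part (a) is given by the convex sets of~\cite[Section B]{H97}. For $n\geq5$ it is~\cite[Theorem 1.2]{B19}, whose dimensional restriction is removed by~\cite[Theorem 1.2]{BT}. Part (b) is from~\cite{H86,B08}; see also~\cite{B10}. Part (c) is~\cite{BS09}, with~\cite[Section 5]{BW} for orbifolds. Parts (d) and (e) are~\cite{B09} and~\cite{BN}.

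\subsection{Models and necks}

A \textbf{model} is a round cylinder $\bS^{n-1}\times\bR$ or a Bryant soliton $ds^2+f(s)^2g_{\bS^{n-1}}$, of any scale. The Bryant soliton is real analytic and has positive curvature operator. Its scalar curvature has a single critical point, a nondegenerate maximum at the tip, and its rescalings at infinity converge to the cylinder~\cite{Chow}. In particular, pointed models with $\rho=1$ at the base point form a compact family.

The radial and orbital sectional curvatures of the Bryant soliton satisfy
\begin{equation}\label{eq:bryant}
0<k_{\rm rad}\leq k_{\rm orb}.
\end{equation}
Indeed, by~\cite{AK}, the function $a=f^2(k_{\rm orb}-k_{\rm rad})$ solves $a_t=a_{ss}+(n-5)\frac{f_s}{f}a_s-4(n-2)\frac{f_s^2}{f^2}a$. On a steady soliton, $a_t$ is a multiple of $a_s$, so $a$ has no negative minimum. It vanishes at the tip and tends to $1$ at infinity.

\begin{definition}
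A point $x\in M$ is \textbf{$\ve$-modeled} if there are a model $\bar M$, a point $p\in\bar M$ with $\rho(p)=1$, and an \'etale map $\Phi:B(p,1/\ve)\to M$ with $\Phi(p)=x$, such that $\rho(x)^{-2}\Phi^*g$ is $\ve$-close to the model metric in $C^{\lfloor1/\ve\rfloor}$. If $\bar M$ is the cylinder, we call $\Phi$ an \textbf{$\ve$-neck} centered at $x$.
\end{definition}

We do not require $\Phi$ to be injective. For small $\ve$, at an $\ve$-modeled point of a Ricci flow,
\begin{equation}\label{eq:derivative}
|\nabla\rho|+|\partial_t\rho^2|+\rho^4|\partial_t\Rm|\leq C(n).
\end{equation}

Hamilton~\cite[Section C]{H97} showed that a sufficiently fine neck has a \emph{normal parametrization} away from its ends, in which the cross-sections have constant mean curvature and are harmonically parametrized. It converges to the given parametrization, up to isometry, as $\ve\to0$. Two normal parametrizations differ on their overlap by an isometry of the standard cylinder, and normal necks along a curve merge into one. His necks are local diffeomorphisms and the statements involve only the pulled-back metrics, so they apply to \'etale maps.

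Consequently, the region covered by fine necks carries a canonical metric locally isometric to the standard cylinder. It is foliated by compact \textbf{leaves} $\bS^{n-1}/\Gamma$, with $\Gamma\subset O(n)$ finite. We write $z$ for the normal axial coordinate. An $\ve$-neck is a \textbf{product neck} if the leaves with $|z|\leq\frac1{4\ve}$ are pairwise distinct.

We now fix three constants, depending only on $n$. First, $\ve_1$ is so small that the preceding discussion applies to $2\ve_1$-necks; one more condition is imposed before Proposition~\ref{prop:modeled}. Next, $D\gg\ve_1^{-2}$ is such that, on the Bryant soliton with $\rho=1$ at the tip, every point at distance at least $D$ from the tip is the center of an $\ve_1/2$-neck. Finally, $\ve\ll1/D$.

\begin{lemma}\label{lem:geodesic}
\begin{enumerate}[(i)]
\item If an $\ve$-modeled point $x$ is the midpoint of a minimizing geodesic of length $\rho(x)/\ve$, then $x$ is the center of an $\ve_1$-neck.
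\item If the center $x$ of a $\delta'$-neck, $\delta'\leq\ve_1$, is the midpoint of a minimizing geodesic of length $\rho(x)/\delta'$, then the neck is a product neck.
\end{enumerate}
\end{lemma}
\begin{proof}
The lift of a minimizing geodesic under an \'etale map is minimizing. If (i) failed for arbitrarily small $\ve$, the Bryant soliton would therefore contain a line.

For (ii), a coincidence of two leaves is induced by an isometry with $z\mapsto\pm z+c$. We continue it along the neck, and iterate it if it is a short translation. This gives two coincident leaves in $|z|\leq\frac{3}{8\delta'}$ whose coordinates differ by at least $\frac1{8\delta'}$. The geodesic crosses both. Since a leaf has diameter at most $4\rho(x)$, it is not minimizing.
\end{proof}

\subsection{Connected sums}

Consider a locally finite family of disjoint two-sided hypersurfaces in $M$, each identified with some $\bS^{n-1}/\Gamma$. Cut $M$ along them and attach $B^n/\Gamma$ on both sides. We say that $M$ is a \textbf{connected sum} of the resulting components. These are the vertices of a graph whose edges are the hypersurfaces.

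Any embedding of $B^n/\Gamma$ is isotopic, fixing its center, to an orthogonal one in a linear chart, by the isotopy $x\mapsto t^{-1}\phi(tx)$ and polar decomposition; see~\cite{Hu-compact}. So the attached balls may be shrunk and taken to be standard. If each summand is itself a connected sum, we move its hypersurfaces off the centers of these balls and then shrink the balls. Thus a connected sum of connected sums of spherical orbifolds is again such a sum.

\section{A family of invariant sets that pinch toward the cylinder}\label{sec:pinching}

For a convex function $\psi$, we write $\psi'(R;V)$ for the one-sided directional derivative. It is upper semicontinuous in $(R,V)$. For a maximum of convex functions over a compact family, it is the largest directional derivative among the maximizers.

\begin{lemma}\label{lem:psi}
Given $\theta>0$, there are $\eta>0$ and a convex, positively homogeneous, $O(n)$-invariant function $\psi$ on the space of curvature tensors such that, for $R\in K_\theta$:
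\begin{enumerate}[(i)]
\item if $\psi(R)\geq0$, then $\psi'(R;\cQ(R))\leq0$;
\item if $\psi(R)\leq0$, then $E\geq\eta\scal(R)\id$, and $R$ is a multiple of $C_v$ whenever $\Ric(v,v)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We take $\psi=\max\{\psi_1,\psi_2\}$, where each $\psi_i$ satisfies (i). Let $R\in K_\theta$ have $\scal(R)=1$, and let $v$ be a unit vector. Denote by $R_v$ the restriction of $R$ to $v^\perp$, and let $H=R(v,\cdot,v,\cdot)\geq0$. Nonnegativity of the sectional curvature gives
\begin{equation}\label{eq:CS}
R(v,x,y,x)^2\leq R(v,x,v,x)\,R(y,x,y,x).
\end{equation}
By polarization, all components of $R$ that involve $v$ are $O(\Ric(v,v)^{1/2})$. In the formula for $\cQ(R)$ on $v^\perp$, such components occur only in pairs. Hence
\begin{equation}\label{eq:Qv}
|\cQ(R)_v-\cQ(R_v)|\leq C\Ric(v,v),
\end{equation}
where $\cQ(R_v)$ is computed in dimension $n-1$.

\smallskip\noindent\textbf{The function $\psi_1$.}
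If $\Ric(v,v)=0$, then $R$ is the product of $R_v$ with a line, so $R_v$ is strictly PIC1. These tensors $R_v$ form a compact set $\mathcal C$. Let $F$ be a pinching set in dimension $n-1$, as in Theorem~\ref{thm:quoted}(b), that contains a neighborhood of $\mathcal C$. The function $\nu_0(S)=\inf\{\mu>0:S\in\mu F\}$ is convex, homogeneous, and finite near $\mathcal C$. It is nonincreasing along Hamilton's ODE, because each $\mu F$ is invariant. It vanishes only on tensors of constant curvature. For large $L$, the function $\nu(S)=\inf_{S'}(\nu_0(S')+L|S-S'|)$ is convex, homogeneous and $L$-Lipschitz, and it equals $\nu_0$ near $\mathcal C$. We define
\[
\psi_1(R):=\max_{|v|=1}\bigl(\nu(R_v)-\Lambda\Ric(v,v)\bigr).
\]
Suppose that $\psi_1(R)\geq0$ and that $v$ is a maximizer. Then $\Ric(v,v)\leq C/\Lambda$. For large $\Lambda$, compactness shows that $R_v$ is close to $\mathcal C$ and that $\Ric\geq c>0$ on $v^\perp$. By~\eqref{eq:Qv},
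\[
\nu'(R_v;\cQ(R)_v)\leq CL\Ric(v,v),\qquad \Ric(\cQ(R))(v,v)=2\langle H,\Ric\rangle\geq2c\Ric(v,v).
\]
The constants do not depend on $\Lambda$, so (i) holds for large $\Lambda$. If $\psi_1(R)\leq0$ and $\Ric(v,v)=0$, then $\nu_0(R_v)=0$, so $R$ is a multiple of $C_v$.

\smallskip\noindent\textbf{The function $\psi_2$.}
Suppose that $E(v,v)=0$. Then $R_v=0$, and~\eqref{eq:CS} gives $\Ric=H+(\tr H)\,v\otimes v$. Hence
\[
E(\cQ(R))(v,v)=|\Ric|^2-2\langle H,\Ric\rangle=(\tr H)^2-|H|^2.
\]
This is positive, since otherwise $H$ has rank at most one and $R$ is not strictly PIC. By compactness, for small $\eta>0$, the inequality $E(v,v)\leq\eta$ implies $E(\cQ(R))(v,v)\geq2\eta|\Ric|^2$. So $\psi_2(R):=\max_{|v|=1}(\eta\scal(R)-E(v,v))$ satisfies (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:technical}]
Enlarge the given compact set so that it contains $\lambda C_v$ for all $v$ and all $\lambda$ between $(1+2(n-2)T)^{-1}$ and $((n-2)t_1)^{-1}$. Let $F_t^0$ and $\theta$ be given by Theorem~\ref{thm:quoted}(a), and let $\psi$ be given by Lemma~\ref{lem:psi}.

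Fix $j\geq1$. If $R\in F^0_t$, $\psi(R)\geq0$, and $|R|$ is large, then upper semicontinuity gives
\[
\psi'(R;\cQ(R))<\tfrac2j|\Ric|^2=\tfrac1j\scal(\cQ(R)).
\]
Hence, for large $c_j$, the inequality $\psi\leq\frac1j\scal+c_j$ holds on the compact set and is preserved by solutions of the ODE in $F_t^0$. We let $F_t$ be the subset of $F_t^0$ on which all these inequalities hold. It is asymptotic to $K=K_\theta\cap\{\psi\leq0\}$, which proves (i).

Since $\cQ(C_v)=2(n-2)C_v$, invariance shows that $\lambda C_v\in F_t$ for all $\lambda\geq1$ and $t\geq t_1/2$. Let $\mathcal H$ be the convex cone generated by the $C_v$. It spans the space of tensors with vanishing Weyl part. For $S_0=C_{e_1}+C_{e_2}$, we compute
\[
\cQ(S_0)_{1212}+\cQ(S_0)_{3434}-\cQ(S_0)_{1313}-\cQ(S_0)_{2424}=2(n-2)\neq0.
\]
So the solution of the ODE starting at $S_0$ reaches a tensor $S_1$ with nonzero Weyl part. By scaling, $\lambda S_1\in F_t$ for all large $\lambda$ and all $t\geq t_1$.

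Let $U$ be the interior of the convex cone generated by $\mathcal H$ and the $O(n)$-orbit of $S_1$. It is nonempty, because the space of Weyl tensors is irreducible under $O(n)$. Averaging over $O(n)$ gives $I\in U$, and hence $(1-s)C_v+sI\in U$ for $0<s\leq1$. Each element of $U$ is a convex combination of generators with the same scalar curvature. This proves (ii).
\end{proof}

\section{Limits without an injectivity radius bound}\label{sec:limits}

Throughout this section, $K$ is a cone as in Theorem~\ref{thm:technical}(i).

\begin{lemma}\label{lem:trichotomy}
Let $g(t)$, $t\in(-a,0]$, be a possibly incomplete Ricci flow on a connected manifold, with curvature in $K$. Then $g(0)$ is strictly PIC2, or the flow is flat, or it is locally a shrinking round cylinder.
\end{lemma}
\begin{proof}
If the scalar curvature vanishes somewhere at time $0$, the flow is flat by the strong maximum principle. Otherwise it is positive for $t$ near $0$.

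Suppose that $g(0)$ is not strictly PIC2. We recall from~\cite[Section 6]{B19} why $g(t)$ then splits off a line locally. For $t<0$, the PIC2 inequality is an equality for some frame at each point, and these frames are preserved by parallel transport~\cite{BS08}. Since $\scal>0$, the restricted holonomy group is not $SO(n)$. The other irreducible cases in Berger's list, and the irreducible symmetric spaces other than spheres, are not strictly PIC~\cite{MW,B10}. So $g(t)$ is locally reducible, and strict PIC forces one factor to be a line.

The curvature tensor is therefore a multiple of $C_v$, and Schur's lemma shows that $g(t)$ is locally a round cylinder. Its scalar curvature solves $\frac{d}{dt}\scal=\frac2{n-1}\scal^2$, so it stays positive backward in time.
\end{proof}

We say that a metric has \textbf{pure type} if it is flat, locally a round cylinder, or strictly PIC2. A sequence $(M_k,g_k,x_k)$ of complete connected orbifolds with $\rho(x_k)=1$ is \textbf{tame} if the curvature is uniformly bounded on $B(x_k,A)$ for each $A$, and the charts at any points $y_k\in B(x_k,A)$ subconverge smoothly to a metric of pure type.

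\begin{proposition}\label{prop:tame}
A tame sequence satisfies, along a subsequence, one of the following.
\begin{enumerate}[(i)]
\item $x_k$ is the center of an $\ve_k$-neck, with $\ve_k\to0$.
\item $M_k$ is compact and strictly PIC2, with sectional curvature at least $c>0$.
\item There are open sets $W_k\cong B^n/\Gamma_k$, where $\Gamma_k$ is a local group of $M_k$, that contain balls around $x_k$ of radius tending to infinity. Their universal covers, based at lifts of $x_k$, converge smoothly to a complete, noncompact, strictly PIC2 manifold.
\end{enumerate}
\end{proposition}
\begin{proof}
Overlapping charts have limits of the same type. So all local limits at bounded distance from $x_k$ have the same type, and they are not flat.

Suppose that they are cylindrical. Cover $\bS^{n-1}\times[-L,L]$ by finitely many small convex balls. Choose a frame at $x_k$ adapted to the lowest eigenvector of $\Ric$, and transport it along broken geodesics. Together with the exponential map, this gives maps from the balls to charts of $M_k$, whose pulled-back metrics converge to the cylinder metric. Since the cylinder is simply connected, each loop in the nerve is a product of loops that lie in single charts. Hence these maps agree on overlaps up to errors that tend to zero in $C^\infty$. The center of mass construction patches them to an \'etale map; compare~\cite[Section C]{H97}. As $L$ is arbitrary, (i) holds.

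Suppose now that the local limits are strictly PIC2. For each $A$ and large $k$, the metric on $B(x_k,A)$ is strictly PIC2, with sectional curvature at least $c(A)>0$. If the diameters are bounded, then (ii) holds. Otherwise, let $(X,x)$ be the noncompact Gromov--Hausdorff limit. We adapt the constructions of~\cite{CG,GM,GW}. Choose $A_k\to\infty$ so slowly that $B(x_k,2A_k)$ has positive sectional curvature and is $o(1)$-close to $B(x,2A_k)$. Define
\[
b_k:=A_k-d\bigl(\cdot\,,M_k\setminus B(x_k,A_k)\bigr),\qquad b:=\lim b_k.
\]
We have $b_k\leq d(x_k,\cdot)$, and $b(\gamma(s))\geq s-1$ along each ray $\gamma$ from $x$. Apply the second variation formula, with a linear test function, to a shortest geodesic from $y\in B(x_k,A)$ to the complement of $B(x_k,A_k)$. For large $k$, it gives
\[
\nabla^2b_k\geq\tfrac18c(A+1)\,(g_k-db_k\otimes db_k)
\]
in the barrier sense. So $e^{b_k}$ is strictly convex on $B(x_k,A)$.

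For each $s>0$ there is an $A$ such that $b_k>s$ on $\partial B(x_k,A)$ for large $k$. Otherwise, convexity gives arbitrarily long segments from $x$ on which $b\leq s$, and these converge to a ray, which is impossible.

The Greene--Wu convolution commutes with local isometries, so it approximates $e^{b_k}$ by a smooth strictly convex function $f_k$ on a ball of slowly growing radius. Let $W_k$ be the component containing $x_k$ of a sublevel set of $f_k$, at a level tending slowly to infinity. All critical points of $f_k$ are nondegenerate minima, so $W_k$ contains exactly one, say $p_k$. It lies at bounded distance from $x_k$. The gradient flow identifies $W_k$ with $B^n/\Gamma_k$, where $\Gamma_k$ is the local group at $p_k$. In the universal cover, the ball of any fixed radius around the unique lift of $p_k$ is the full preimage of the corresponding ball in $M_k$.

It remains to bound the injectivity radius of the cover on a fixed sublevel set of $f_k$. This set is compact and totally convex, and the curvature is bounded near it. If the minimum of the injectivity radius on it were very small, it would be realized by a geodesic loop contained in the set. By minimality at its midpoint, the loop would be a closed geodesic. This contradicts strict convexity, so (iii) holds.
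\end{proof}

\begin{lemma}\label{lem:open-necks}
Let $N$ be a complete noncompact manifold with positive sectional curvature. Every $2\ve_1$-neck in $N$ is a product neck whose leaves are embedded spheres. The radii of a divergent sequence of such necks are bounded below.
\end{lemma}
\begin{proof}
By~\cite{GM,GW}, $N\cong\bR^n$, and there is a point $p$ such that $d(p,\cdot)$ has no critical points other than $p$. A translational identification of leaves would make $N$ compact. A reflection would produce a closed one-sided hypersurface. So the neck is a product neck, with leaves $\bS^{n-1}/\Gamma$.

Choose a leaf $\Sigma$ at distance at least $\rho/(20\ve_1)$ from $p$. It separates $N$. Every shortest geodesic from $p$ to a point of $\Sigma$ arrives almost orthogonally, from the side containing $p$. Hence there is a vector field on $N\setminus\{p\}$ that increases $d(p,\cdot)$, is radial near $p$, and crosses $\Sigma$ away from the side of $p$. Its flow lines run from $p$ to infinity and cross $\Sigma$ at most once. So $p$ lies on the compact side, and each flow line crosses $\Sigma$ exactly once. Thus $\Sigma\cong\bS^{n-1}$ and $\Gamma$ is trivial.

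Finally, let $b$ be a convex Busemann function. Since $N$ does not split, the measure $\Delta b\geq0$ has positive mass on some ball around $p$. If the neck has small radius and is far away, the compact side of $\Sigma$ contains this ball. Since $|\nabla b|\leq1$, the area of $\Sigma$ is at least this mass.
\end{proof}

\section{Ancient solutions}\label{sec:ancient}

Consider a complete ancient solution with bounded curvature which is weakly PIC2 and has $\scal>0$. Theorem~\ref{thm:quoted}(d), with $T=\infty$ and $V=-\nabla\log\scal$, gives
\begin{equation}\label{eq:harnack}
\partial_t\log\scal\geq|\nabla\log\scal|^2,\qquad \scal(y,t)\leq\scal(x,0)\exp\Bigl(\frac{d_t(x,y)^2}{4|t|}\Bigr)\quad\text{for }t<0.
\end{equation}

\begin{proposition}\label{prop:gradient}
If in addition $E\geq\eta\scal\cdot g$, then $\partial_t\scal\leq C(n,\eta)\scal^2$.
\end{proposition}
\begin{proof}
Let $q=\partial_t\log\scal$. Suppose that, for each $k$, some solution has a point at time $0$ with $q\geq k\scal$. By completeness, we can choose such a point $x_k$ so that $q\leq4q(x_k)$ at all points of $B(x_k,q(x_k)^{-1/2})$ where $q\geq k\scal$. Rescale so that $q(x_k)=1$. Then $\sigma_k:=\scal(x_k,0)\leq1/k$. Let $u_k=\scal/\sigma_k$.

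At time $0$, we have $|\nabla\log u_k|^2\leq q\leq\max\{4,u_k\}$ on $B(x_k,1)$. Hence $u_k\leq e$ on $B(x_k,\frac12)$ at time $0$, and therefore at all earlier times. By~\eqref{eq:harnack}, $u_k$ is also locally uniformly bounded for $t<0$. In these regions, $|\Rm|\leq C\sigma_ku_k\to0$.

Pull the flows back by the exponential map at $(x_k,-1)$. They converge to the static Euclidean metric on
\[
\bigl(\bR^n\times(-\infty,0)\bigr)\cup\bigl(B(0,\tfrac12)\times(-\infty,0]\bigr).
\]
The tensors $\Rm/\sigma_k$ are locally bounded and satisfy the heat equation up to a potential that tends to zero. So $u_k$ and $E/\sigma_k$ converge smoothly to solutions $u$ and $\bar E$ of the heat equation, with
\[
\operatorname{div}\bar E=0,\qquad\bar E\geq\eta u\id\geq0,\qquad\partial_tu(0,0)=1.
\]

Let $\mathcal G_\tau$ be the Euclidean heat kernel. Nonnegative solutions are represented by it. So for $t<0$ and $\tau>0$, with integrands evaluated at $(x+\xi,t-\tau)$,
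\[
0=\sum_{i,j}\partial_i\partial_j\bar E_{ij}(x,t)=\int\mathcal G_\tau(\xi)\,\frac{\bar E(\xi,\xi)}{4\tau^2}\,d\xi-\frac{\tr\bar E(x,t)}{2\tau}.
\]
Consequently,
\[
\partial_tu(x,t)=\int\mathcal G_\tau(\xi)\Bigl(\frac{|\xi|^2}{4\tau^2}-\frac n{2\tau}\Bigr)u\,d\xi\leq\frac{\tr\bar E(x,t)}{2\eta\tau}.
\]
Letting $\tau\to\infty$ gives $\partial_tu\leq0$ for $t<0$. This contradicts $\partial_tu(0,0)=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ancient}]
The curvature lies in some $K_\theta$. Let $\psi$ be as in Lemma~\ref{lem:psi}, and put $w=\psi(\Rm)-\alpha\scal$ with $\alpha>0$. Where $w>0$, we have $(\partial_t-\Delta)w\leq-2\alpha|\Ric|^2\leq-cw^2$ in the barrier sense. The maximum principle on $[t_0,t]$ gives $w\leq(c(t-t_0))^{-1}$. Letting $t_0\to-\infty$ and $\alpha\to0$, we find that the curvature lies in $K=K_\theta\cap\{\psi\leq0\}$. By Lemma~\ref{lem:trichotomy} and uniqueness~\cite{CZu}, the solution is a quotient of a shrinking cylinder or is strictly PIC2 at all times. We consider the second case.

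We claim that $\vol B(x,\rho(x))\geq\kappa\rho(x)^n$ at all points and times, for some $\kappa>0$. Otherwise, after rescaling and shifting time, there are points with $\rho(x_k,0)=1$ and $\vol B(x_k,1)\to0$. By Proposition~\ref{prop:gradient} and~\eqref{eq:harnack}, there is a $c>0$ such that $\rho\geq\frac12$ on $B_0(x_k,c)\times(-\infty,0]$ and $\rho(x_k,-c)\leq2$. Hence the volume of $B_{-c}(x_k,c)$ at time $-c$ also tends to zero.

By~\eqref{eq:harnack}, Shi's estimates, and Lemma~\ref{lem:trichotomy}, the slices at time $-c$ form a tame sequence after a bounded rescaling. We apply Proposition~\ref{prop:tame}. Case (ii) does not occur. In case (i), the necks are embedded by Lemma~\ref{lem:open-necks}. In case (iii), the groups $\Gamma_k$ are trivial. Either way the volumes are bounded below, which proves the claim.

If $|\Rm|\leq s^{-2}$ on $B(x,s)$, then $s\leq C\rho(x)$. So the claim and the Bishop--Gromov inequality show that the solution is noncollapsed on all scales. The theorem now follows from Theorem~\ref{thm:quoted}(e).
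\end{proof}

\section{Surgery with Bryant caps}\label{sec:surgery}

Surgery on a product neck means that we cut along the central leaf $\bS^{n-1}/\Gamma$ and attach a \textbf{cap} $B^n/\Gamma$ on each side, using the normal parametrization. Nothing else is removed, and the metric outside the caps is unchanged.

\begin{lemma}\label{lem:cap}
Let $U$ be an open convex $O(n)$-invariant cone containing $(1-s)C_v+sI$ for $0<s\leq1$, and let $\delta>0$. For all sufficiently small $\delta'$, surgery can be performed on any product $\delta'$-neck of radius $h$ so that the following hold.
\begin{enumerate}[(i)]
\item Every point within distance $h/(10\delta')$ of a cap is $\delta$-modeled. Each cap has diameter at most $C(\delta)h$, satisfies $c(\delta)h\leq\rho\leq2h$, and contains a tip at which the curvature tensor is a multiple of $I$.
\item At each point of a cap, the curvature tensor is either an element of $U$ with $\scal\geq h^{-2}$, or a convex combination of such an element and the curvature tensor at a point of the neck.
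\end{enumerate}
\end{lemma}
\begin{proof}
We may assume that $h=1$. Let $\chi$ be a smooth function with $\chi=1$ on $(-\infty,0]$, $\chi=0$ on $[1,\infty)$, $\chi'<0$ on $(0,1)$, and $\chi(s)=e^{-1/(1-s)}$ just below $1$. Starting from the Bryant warping function $f$, define $\tilde f$ by
\[
\tilde f(0)=0,\qquad\tilde f'(s)=\chi\Bigl(\frac{s-s_0}{f(s_0)}\Bigr)f'(s).
\]
The metric $ds^2+\tilde f^2g_{\bS^{n-1}}$ has a cylindrical end, which we rescale to radius $1$. As $s_0\to\infty$, the transition region converges smoothly to the cylinder. Fix $s_0$ so large that every point is $\delta/2$-modeled. Before the cylindrical end we have $\tilde f''<0$, so~\eqref{eq:bryant} holds there for large $s_0$. The curvature tensor in that region is $(k_{\rm orb}-k_{\rm rad})C_v+k_{\rm rad}I\in U$.

Away from the tip, write this metric as $e^{-2\varphi(z)}(dz^2+g_{\bS^{n-1}})$, where $\varphi=0$ exactly for $z\leq0$. Then $\varphi'=\tilde f'$ and $\varphi''=-\tilde f\tilde f''$. By the choice of $\chi$, we have $\varphi''\to0$ and $\varphi+\varphi'=o(\varphi'')$ as $z\downarrow0$.

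Let $g$ denote the neck metric, pulled back by the normal parametrization. Choose a cutoff $\zeta(z)$ equal to $1$ for $z\leq z_0$ and to $0$ for $z\geq2z_0$. On the cap $\{z>0\}$, we use the $\Gamma$-invariant metric
\[
\tilde g=e^{-2\varphi}\bigl(\zeta g+(1-\zeta)(dz^2+g_{\bS^{n-1}})\bigr).
\]
For $0<z\leq z_0$, its curvature tensor in an orthonormal frame is
\[
\tilde R=e^{2\varphi}\bigl(R+(\nabla^2\varphi+d\varphi\otimes d\varphi-\tfrac12|d\varphi|^2g)\owedge g\bigr)=(1-\varphi'')R+\varphi''S,
\]
where $S=R+(dz\otimes dz)\owedge g+O((\varphi+\varphi')/\varphi'')$. As $z_0$ and $\delta'$ tend to zero, $S\to I$. We fix $z_0$ so small that $S\in U$ and $\varphi''\leq1$ for all small $\delta'$.

On the rest of the cap, the curvature of the rotationally symmetric metric lies in a compact subset of $U$. The same then holds for $\tilde g$ when $\delta'$ is small. This proves (ii), and (i) holds for small $\delta'$ by construction.
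\end{proof}

We require $\ve_1$ to be so small that Lemma~\ref{lem:cap}(ii) holds with $\delta'=\ve_1$ for one fixed cap, when $U$ is the cone of strictly PIC2 tensors.

\begin{proposition}\label{prop:modeled}
Let $M$ be a complete connected orbifold all of whose points are $\ve$-modeled. Then $M$ is a connected sum of spherical orbifolds $\bS^n/G$. Each has $|G|\leq2|\Gamma|$, where $\bS^{n-1}/\Gamma$ is the generic leaf.
\end{proposition}
\begin{proof}
Suppose that a point is not the center of an $\ve_1$-neck. Its model is then a Bryant soliton, with base point within distance $D$ of the tip when $\rho=1$ at the tip. In this scale, the pulled-back scalar curvature has a unique critical point $\tilde w$ within distance $100D$ of the tip. Put $w=\Phi(\tilde w)$.

For $q\in B(\tilde w,10D)$, a shortest geodesic from $\Phi(q)$ to $w$ lifts to a geodesic from $q$ to a critical point of $\scal$, which must be $\tilde w$. So $d(w,\Phi(q))=d(\tilde w,q)$. Geodesics from $\tilde w$ minimize up to length $10D$, hence so do geodesics from $w$. It follows that $B(w,9D)=B(\tilde w,9D)/\Gamma_w$, where the local group $\Gamma_w$ acts isometrically and fixes $\tilde w$. This action preserves each leaf.

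Let $\Omega_w$ be the domain around $w$ bounded by a leaf at distance about $2D$. Its boundary is the central leaf of a product $\ve_1$-neck, and the metric on $B(w,9D)$ is strictly PIC2. By Lemma~\ref{lem:cap}(ii), capping $\Omega_w$ gives a compact strictly PIC2 orbifold with fundamental group $\Gamma_w$. It is spherical by Theorem~\ref{thm:quoted}(c). Since $w$ is the only critical point of $\scal$ in $B(w,10D)$, the domains $\Omega_w$ for distinct points $w$ are disjoint, and they form a locally finite family.

The complement of their interiors is connected and consists of centers of $\ve_1$-necks. With its canonical metric, it is a complete locally cylindrical orbifold bounded by leaves. So it is a quotient of $\bS^{n-1}\times J$ by standard isometries, for a closed interval $J\subset\bR$. Cut it along a locally finite family of generic leaves into pieces $(\bS^{n-1}\times[-a,a])/G$ with $G\subset O(n)\times O(1)$. Capping such a piece gives $\bS^n/G$.
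\end{proof}

\section{Canonical neighborhoods}\label{sec:cn}

Let $(M,g_0)$ satisfy the hypotheses of Theorem~\ref{thm:main}, scaled so that $\scal\geq1$. Choose $t_1<n$ such that the Ricci flow exists with bounded curvature on $[0,t_1]$. Apply Theorem~\ref{thm:technical}, with $T=n$, to a compact set containing all curvature tensors of $g_0$.

We call a component \textbf{small} if it is compact and strictly PIC2, and its universal cover has diameter at most $1$. Small components are spherical, and they remain small under the flow.

We use parameters $r,\delta,\delta',h,\ell$, subject to the following conditions:
\begin{itemize}
\item $\rho>2r$ on $[0,t_1]$, and $\delta\leq\ve$;
\item $\delta'$ is small in terms of $\delta$, so that Lemma~\ref{lem:cap} holds and $1/\delta'\gg C(\delta)+1/\delta$;
\item $2\ell<h\leq\min\{\delta'r,\Lambda_0^{-1/2}\}$.
\end{itemize}

\begin{definition}\label{def:flow}
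A \textbf{flow with surgery} is a finite sequence of complete Ricci flows with bounded curvature, on consecutive intervals in $[0,n]$, starting from $g_0$. Whenever $\inf\rho$ reaches $\ell$, we perform three steps.
\begin{enumerate}[(1)]
\item Discard all small components.
\item Among the centers of product $\delta'$-necks with $\rho=h$, choose a maximal set with mutual distances at least $h/\delta'$, and perform surgery on these necks.
\item Discard all components which are small or on which $\rho<r$.
\end{enumerate}
The orbifold obtained in step (2) also counts as a time slice. The flow satisfies \textbf{(CN)} if every point with $\rho\leq r$ is $\ve$-modeled or lies in a small component.
\end{definition}

By the maximum principle, Theorem~\ref{thm:technical}(ii), and Lemma~\ref{lem:cap}(ii), the curvature always lies in $F_t$. In particular, $|\Rm|\leq C(\scal+1)$.

Property (CN) survives step (2). Indeed, if the model neighborhood of $x$ meets a cut, then $\rho(x)\leq C(\ve)h$. So $x$ lies within distance $h/(10\delta')$ of the cut, and Lemma~\ref{lem:cap}(i) applies.

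The points of a cap are \textbf{born} at the time of surgery, and all original points are born at time $0$. The \textbf{age} of a point is the time since its birth. Going backward in time from a component that is not small, we never meet a small one.

In the next two lemmas we consider a sequence of flows satisfying (CN), rescaled parabolically by $\lambda_k^{-2}$, where $\lambda_k\to0$ and $\lambda_k\leq2r_k$. All points lie in components that are not small, at original times at least $t_1/2$. After rescaling, \eqref{eq:derivative} holds wherever $\rho\leq\frac12$, and every limit of curvature tensors lies in $K$.

\begin{lemma}\label{lem:local}
Let $y_k$ be points with bounded curvature. There is a $c>0$ such that the curvature stays bounded on $B(y_k,c)$ for a backward time $c^2$, as long as the points exist. If the ages of the points in $B(y_k,c)$ are bounded below, or if $\delta_k\to0$, then the charts at $y_k$ subconverge smoothly to a metric of pure type.
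\end{lemma}
\begin{proof}
The first assertion follows from~\eqref{eq:derivative}. If the ages are bounded below, Shi's estimates give a limit flow, to which Lemma~\ref{lem:trichotomy} applies.

Otherwise, the least age $\tau_k$ in the ball tends to zero. At that earlier time, the ball contains a $\delta_k$-modeled point with bounded curvature. Since $\delta_k\to0$, the charts at that time converge smoothly to a piece of a model or of Euclidean space. Shi's local estimates with initial derivative bounds~\cite{Chow} show that the limit is unchanged over the time $\tau_k$.
\end{proof}

\begin{lemma}\label{lem:bounded}
Suppose that $\delta_k\to0$, or that $\delta_k$ is constant and $\lambda_k=h_k$. If the curvature is bounded at points $x_k$, then it is uniformly bounded on $B(x_k,A)$ for each $A$.
\end{lemma}
\begin{proof}
In the second case, points are born with $\rho\geq c(\delta)$. By~\eqref{eq:derivative}, points with much smaller $\rho$ have age bounded below. So in both cases Lemma~\ref{lem:local} applies at all points with sufficiently small $\rho$, even after further rescaling.

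Suppose that the assertion fails, and let $\gamma_k$ be a shortest geodesic of bounded length from $x_k$ to a point whose curvature tends to infinity. Let $a$ be the first parameter near which the curvature on $\gamma_k$ is unbounded. By~\eqref{eq:derivative}, the limit $\rho(s)$ of $\rho(\gamma_k(s))$ tends to zero as $s\uparrow a$. The curvature is bounded on a model neighborhood, so $\rho(s)\leq2\ve(a-s)$ for $s$ near $a$. By Lemma~\ref{lem:geodesic}(i), these points of $\gamma_k$ are centers of $\ve_1$-necks.

Merge these necks, pull back the metrics to $\bS^{n-1}\times J_k$, and pass to the limit. We obtain a manifold $\bS^{n-1}\times[0,\infty)$ with curvature in $K$. Its completion adds a single point $o$ at the far end. Let $d$ be the distance from $o$. Then $\rho\leq d$, and shortest curves between points near $o$ stay in the manifold, because each leaf has diameter at most $4\rho$. Laplacian comparison from points tending to $o$ shows that
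\[
\mu:=n-\Delta(d^2/2)
\]
is a nonnegative measure near $o$. For a nonnegative bump function $\chi$ supported in $(1,2)$, put $V(s)=s^{-n}\int\chi(d/s)\,d{\vol}$. Integration by parts gives
\[
V'(s)=-s^{-n-1}\int\chi(d/s)\,d\mu\leq0.
\]
Since $\rho\leq d$, the function $V$ is bounded. Hence $\int d^{-n}\,d\mu$ is finite near $o$. Since $V$ is also bounded below as $s\to0$, there are points $q_j$ with $d(q_j)\to0$ and $\rho(q_j)\geq c\,d(q_j)$.

Rescale by $d(q_j)^{-2}$. By Lemma~\ref{lem:local}, applied to a diagonal sequence, small balls around $q_j$ converge to a nonflat metric of pure type. The rescaled measures $\mu$ tend to zero. So the limit $w$ of the functions $d^2/2$ is smooth and satisfies $\Delta w=n$ and $|\nabla w|^2=2w>0$. The Bochner formula gives
\[
n=|\nabla^2w|^2+\Ric(\nabla w,\nabla w).
\]
Thus $\nabla^2w=g$ and $\Ric(\nabla w,\nabla w)=0$. The limit is therefore a cylinder, and $\nabla w$ is tangent to its parallel axis. This contradicts $\nabla^2w=g$.
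\end{proof}

\begin{proposition}\label{prop:cn}
There are $r,\delta>0$ with the following property, for all admissible $\delta',h,\ell$. If a flow with surgery satisfies (CN) on $[0,t]$, then every point at time $t$ with $\rho\leq2r$ is $\ve/2$-modeled or lies in a small component.
\end{proposition}
\begin{proof}
Otherwise there are counterexamples $(x_k,t_k)$ with $r_k,\delta_k\to0$. Rescale so that $\rho(x_k)=1$, and shift $t_k$ to $0$. By Lemmas~\ref{lem:local} and~\ref{lem:bounded}, the components containing $x_k$ form a tame sequence. Case (i) of Proposition~\ref{prop:tame} contradicts the choice of $x_k$. So does case (ii), since by Myers' theorem the component is then small. Hence case (iii) holds, with a limit $N\cong\bR^n$. It suffices to show that $N$ is the Bryant soliton.

\smallskip\noindent\textbf{Step 1: $N$ has bounded curvature.}
Points of large curvature are $\ve$-modeled, so each has an $\ve_1$-neck of comparable radius nearby. These necks lift to the universal covers of the $W_k$. If the curvature of $N$ were unbounded, $N$ would contain a divergent sequence of $2\ve_1$-necks with radii tending to zero. This contradicts Lemma~\ref{lem:open-necks}. So $\scal\leq\Lambda$ on $N$, and the injectivity radius of $N$ is bounded below~\cite{GM}.

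\smallskip\noindent\textbf{Step 2: Extension backward in time.}
Let $N_j$ be a compact exhaustion of $N$. Let $\tau_{j,k}$ be the least age of a point in the image of $N_j$ in the $k$-th flow. Put $\tau_j=\lim_k\tau_{j,k}$ and $\tau=\lim_j\tau_j\in[0,\infty]$. Let $T_*\in[0,\tau]$ be the supremum of the times $T'<\tau$ for which the curvature on $N_j\times[-T',0]$ is bounded, for large $k$, by a constant independent of $j$. If $T_*>0$, we obtain a complete limit flow on $N\times(-T_*,0]$ with curvature in $K$.

Suppose that $0<T_*<\infty$. We claim that the limit flow has bounded curvature. A limit of this flow along points that diverge in $N$ splits off a line at time $0$, by Toponogov's theorem~\cite{KL08}. By Lemma~\ref{lem:trichotomy}, it is flat or a shrinking cylinder. So for each fixed $t'$, we have $\scal(\cdot,t')\leq\Lambda+1$ outside a compact set $N'$. Take $t'$ close to $-T_*$. Then~\eqref{eq:derivative} bounds the curvature outside $N'$ on all of $(-T_*,t']$.

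By Theorem~\ref{thm:quoted}(d), $\scal\leq\Lambda T_*/(t+T_*)$. The distance distortion estimate~\cite[Lemma 8.3]{P1} then gives $d_t\leq d_0+C$. So $N'$ stays within bounded distance of a point of bounded curvature, and Lemma~\ref{lem:bounded} proves the claim.

If $T_*<\infty$, the claim (or Step 1, if $T_*=0$) and~\eqref{eq:derivative} give a curvature bound on $N_j\times[-\min\{T_*+c,\tau_{j,k}\},0]$. Here $c>0$ and the bound are independent of $j$. Therefore $T_*=\tau$ in all cases.

\smallskip\noindent\textbf{Step 3: Identification of the limit.}
If $\tau=\infty$, the limit is ancient, and it has bounded curvature by Theorem~\ref{thm:quoted}(d). Theorem~\ref{thm:ancient} shows that it is the Bryant soliton.

Suppose that $\tau<\infty$, and let $j$ be large. At time $-\tau_{j,k}$, the image of $N_j$ lies within bounded distance of a newly born point. This point is $\delta_k$-modeled and has bounded curvature. As in Lemma~\ref{lem:local}, the flows converge smoothly on the interior of $N_j$ up to time $-\tau_j$. At that time the limit is locally isometric to a model or to Euclidean space, with derivative bounds independent of $j$.

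Letting $j\to\infty$, we see that the complete metric $g(-\tau)$ is locally of the same form, and in particular is real analytic. Since $N$ is simply connected, $g(-\tau)$ is globally isometric to a model or to Euclidean space. By uniqueness~\cite{CZu}, so is $g(0)$. Being strictly PIC2, it is the Bryant soliton.
\end{proof}

\begin{proposition}\label{prop:necks}
Given $r,\delta,\delta'$, there are admissible $h,\ell$ with the following property. Suppose that (CN) holds up to and including step (2) of a surgery. Then no component that remains after step (3) contains a point with $\rho\leq2\ell$.
\end{proposition}
\begin{proof}
Suppose that this fails along a sequence with $h_k\to0$ and $\ell_k/h_k\to0$. After step (2), some component that is not small contains a shortest geodesic $\gamma_k$ from a point with $\rho\geq r$ to a point with $\rho\leq2\ell_k$. Choose $y_k=\gamma_k(0)$ with $\rho(y_k)=h_k$, and rescale so that $h_k=1$.

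By~\eqref{eq:derivative} and Lemma~\ref{lem:bounded}, $\rho$ is bounded above and below on $B(y_k,A)$ for each $A$. So both endpoints of $\gamma_k$ tend to infinity. By Lemma~\ref{lem:geodesic}(i), the points $\gamma_k(s)$ with $|s|\leq A$ are centers of $\ve_1$-necks for large $k$. Along them $\rho\leq1+C\ve_1|s|$, so for large $A$ the leaves through $\gamma_k(\pm A)$ are at distance at least $A/2$ from $y_k$. The leaves in between therefore cover $B(y_k,A/2)$. In particular, at bounded distance from $y_k$, every curvature tensor is close to a multiple of some $C_v$.

We claim that the ages of the points in $B(y_k,A)$ are bounded below. Otherwise, one of these points belongs to a cap whose age tends to zero. By~\eqref{eq:derivative}, as long as this cap is intact, its diameter stays below $2C(\delta)$ and the curvature at its tip stays close to a multiple of $I$. No later cut can meet it, because the corresponding $\delta'$-neck would contain the tip. So the tip survives to the present time, at bounded distance from $y_k$. This contradicts the previous paragraph.

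By Lemma~\ref{lem:local}, the sequence is tame. The second variation formula on $\gamma_k|_{[-A,A]}$ gives
\[
\limsup_{k\to\infty}\int_{-1}^1\Ric(\gamma_k',\gamma_k')\,ds\leq\frac CA
\]
for every large $A$. So the local limit at $y_k$ is not strictly PIC2, and case (i) of Proposition~\ref{prop:tame} holds. By Lemma~\ref{lem:geodesic}(ii), $y_k$ is the center of a product $\delta'$-neck for large $k$. By the claim, $B(y_k,2/\delta')$ meets none of the caps just attached. So $y_k$ could have been added to the set chosen in step (2), which contradicts maximality.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Choose $r,\delta$ by Proposition~\ref{prop:cn}, then $\delta'$, and then $h,\ell$ by Proposition~\ref{prop:necks}. We run the flow of Definition~\ref{def:flow}.

Property (CN) is vacuous on $[0,t_1]$, and it survives surgery. On each smooth stage after time $t_1$, the curvature and its derivatives up to order $1/\ve+2$ are uniformly bounded, by Shi's estimates and the construction of the caps. So the improved conclusion of Proposition~\ref{prop:cn} at one time implies (CN) for a definite further time. Thus (CN) always holds.

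By Proposition~\ref{prop:necks}, $\inf\rho\geq2\ell$ after each surgery. The next surgery therefore occurs at least a time $c\ell^2$ later. On the smooth stages, $\inf\scal$ grows at least as fast as the solution of $\sigma'=\frac2n\sigma^2$. The caps have $\rho\leq2h<r$. Hence, before time $n/2$ and after finitely many surgeries, we have $\rho<r$ everywhere. We then discard all remaining components.

Each discarded component is small or consists of $\ve$-modeled points. By Theorem~\ref{thm:quoted}(c) and Proposition~\ref{prop:modeled}, it is a connected sum of spherical orbifolds. Undoing the surgeries in reverse order proves (i).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $\bS^n/G$ be a summand. Since $M$ is a manifold, its singular points are isolated, and each is the center of an attached ball. We recall from~\cite{CTZ,Hu-compact} that the points of $\bS^n$ with nontrivial stabilizer, if there are any, form a single antipodal pair.

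Indeed, an involution with a fixed point acts as $-1$ on a hyperplane. The product of two such involutions fixes a subspace of dimension at least $n-1$, so they coincide. For odd $n$, all stabilizers have order at most two, and the assertion follows. For even $n$, the stabilizers lie in $G\cap SO(n+1)$, each nontrivial element of which fixes exactly one pair. The orbit count used for finite subgroups of $SO(3)$ gives either a common axis or three singular orbits. In the latter case, more than two points have stabilizers of even order, which is impossible.

So a singular summand, with the balls around its singular points removed, has the form $(\bS^{n-1}\times[-1,1])/G$ with $G\subset O(n)\times O(1)$. The edges with nontrivial group therefore form disjoint chains. The gluing maps may be taken orthogonal, so each chain assembles to a quotient of $\bS^{n-1}\times\bR$ by standard isometries. The remaining edges are ordinary connected sums.

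It remains to prove finiteness, and we may assume that there is an ordinary edge. Along a chain, the edge groups $\Gamma$ are conjugate and $|\Gamma|\leq|G|\leq2|\Gamma|$. Each chain meets an ordinary edge. So to bound all the groups, it suffices to bound $|G|$ for summands adjacent to an ordinary edge. If that edge comes from Proposition~\ref{prop:modeled}, then $|G|\leq2$.

Otherwise, let $x$ be the tip of the corresponding cap. At its birth, $\vol B(x,1)$ has a uniform lower bound. Such a bound persists, with a smaller constant, under the flow, because curvature and time are bounded. It also persists under a later surgery: if a cut with group $\Gamma$ passes within distance $h$ of $x$, then the volume bound controls $|\Gamma|$, and hence the volume of the capped neck. The number of surgery times is bounded. Thus $\vol B(x,\ell)\geq c>0$ when the component of $x$ is discarded, with $c$ independent of the edge.

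If this component is small, Bishop's inequality on its universal cover gives $|G|\leq C/c$. If it is $\ve$-modeled, with generic leaf $\bS^{n-1}/\Gamma$, then $c\leq\vol B(x,\ell)\leq C/|\Gamma|$, and $|G|\leq2|\Gamma|$.

Finally, $O(n+1)$ has only finitely many conjugacy classes of subgroups of bounded order, and the isometry group of each $\bS^{n-1}/\Gamma$ has finitely many components. So the nonsingular summands and the chains fall into finitely many diffeomorphism types.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:compact}]
By Theorem~\ref{thm:main} and van Kampen's theorem, the orbifold fundamental group of $M$ is that of a finite graph of finite groups. The vertex groups, and hence all local groups, inject into it, and it has a free subgroup of finite index~\cite{Serre}. The corresponding cover is a manifold assembled from punctured spheres by orthogonal maps. Passing to an orientable cover proves (i).

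If the group is finite, then the graph is a tree and some vertex group is the whole group. Each other vertex group equals the group of the edge leading toward that vertex. At a terminal vertex, the group therefore fixes the center of the attached ball, and the complement of that ball is again a standard ball. Removing this summand does not change the diffeomorphism type. By induction, $M$ is spherical. For the last assertion, apply this to the quotient by the finite group and lift the diffeomorphism to the universal covers.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
By the Mayer--Vietoris sequence, a connected sum of spherical orbifolds has no rational homology in degrees $2,\dots,n-2$. This excludes $\bR^2\times\bS^{n-2}$.

Let $\bar g=g_{\mathbb H^2}+g_{\bS^{n-2}}$, and let $w>0$ be a function on the hyperbolic plane. The following criterion is a case of the computation in~\cite[Section 3]{CW2}. The metric $g=w^2\bar g$ is conformally flat, with Schouten tensor
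\[
A=\tfrac12\bigl(1-w^{-2}|dw|^2\bigr)\bar g-B,\qquad B:=g_{\mathbb H^2}+w^{-1}\nabla^2w-2w^{-2}dw\otimes dw.
\]
Its isotropic curvatures are twice the traces of $A$ over four-planes. If $B\geq0$, they are at least
\[
2w^{-2}\bigl(2-2w^{-2}|dw|^2-\tr B\bigr)=-2w^{-3}\Delta w.
\]

Let $s$ be the distance from a point of $\mathbb H^2$, and let $u=3+\log\cosh s$. Then $|du|\leq1$, $0\leq\nabla^2u\leq g_{\mathbb H^2}$, and $\Delta u\geq1$. For $w_1=u^{-1/2}$, we find
\[
\frac{\nabla^2w_1}{w_1}\geq-\frac16g_{\mathbb H^2},\qquad\frac{2|dw_1|^2}{w_1^2}\leq\frac1{18},\qquad-\frac{\Delta w_1}{w_1}\geq\frac1{2u}-\frac3{4u^2}\geq\frac1{4u}.
\]
So $B\geq0$ for both $w=w_1$ and $w=1+w_1$.

The first choice has isotropic curvature at least $\frac12$. It is complete, with distance comparable to $\sqrt s$ for large $s$, and $|\Rm|\leq Cu$. This proves (i). The second choice is PIC, and its conformal factor lies between $1$ and $2$ and has bounded derivatives. This proves (ii).
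\end{proof}

\end{document}
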